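\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BH}{\mathbb H}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\End}{\mathrm{End}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\nrd}{\operatorname{nrd}}\newcommand{\Nm}{\operatorname{N}}
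\newcommand{\diag}{\operatorname{diag}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
\newcommand{\bsl}{\backslash}\newcommand{\ep}{\epsilon}

\begin{document}
\title[Special 0-cycles on powers of Shimura curves]{Hecke correspondences, Heegner divisors and 0-cycles on powers of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Qiu proved that the Faber--Pandharipande 0-cycle of a Shimura curve with real multiplication vanishes, as the conjecture of Beilinson and Bloch predicts. We prove the prediction of that conjecture for every 0-cycle on $X^n$ which is a polynomial in Hecke correspondences, Heegner divisors and the Hodge class. Here $X$ is any Shimura curve over any totally real field, and $n$ is arbitrary. In particular, the exterior product of two Heegner divisors of degree zero vanishes in the Chow group, whatever their CM fields.
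\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Faber--Pandharipande cycle}
Consider a connected smooth projective complex curve $X$, with genus $g$, canonical class $K$ and diagonal $\Delta:X\to X^2$. Neither the degree nor the Albanese map detects the Faber--Pandharipande cycle
$$Z_K=K\times K-(2g-2)\Delta_*K.$$
Yet it has infinite order in the Chow group if $X$ is very general and $g\geq4$ \cite{GG,Yin}.

Over $\ol\BQ$, Beilinson \cite{Bei} and Bloch \cite{Blo} conjecture that the class of a 0-cycle is determined by its degree and its Albanese image. Qiu \cite{Qiu} confirmed this for $Z_K$ on Shimura curves whose level contains the center. The cycle $Z_K$ is built from two particular divisors, $K$ and $\Delta$. We confirm the conjecture for all 0-cycles built from Hecke correspondences, Heegner divisors and the Hodge class, on all powers of all Shimura curves.

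\subsection{The Albanese kernel}
In this introduction, $\Ch^*$ is the Chow ring over $\BC$ with $\BQ$-coefficients. Given $e\in\Ch^1(X)$ of degree 1, put, as in \cite{Qiu},
$$\wh e=e\times[X]+[X]\times e,\qquad \delta=[\Delta]-\wh e.$$
Then $(\delta\times\delta)_*$ sends a point $(x,y)$ to $(x-e)\times(y-e)$, and it projects $\Ch^2(X^2)$ onto the Albanese kernel. The main theorem of \cite{Qiu} is the identity
\begin{equation}\label{eq:qiu}
(\delta\times\delta)_*\big(\Ch^1_F(X^2)\cdot\wh e\big)=0
\end{equation}
for the curves just mentioned. There $e$ is the normalized Hodge class, and $\Ch^1_F$ consists of the divisors coming from the model over the totally real field $F$. Our aim is to replace the fixed divisor $\wh e$ by an arbitrary special one.

\subsection{Shimura curves}
Let $F$ be totally real, with adeles $\BA$ and finite adeles $\BA_f$. Let $B$ be a quaternion algebra over $F$ split at exactly one real place $\tau$. Write $B^+$ (resp.\ $B^1$) for the group of elements whose reduced norm $\nrd$ is totally positive (resp.\ 1). Through $\tau$, the group $B^+$ acts on the upper half plane $\BH$.

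A discrete subgroup $\Gamma\subset B^+/F^\times$ is a \emph{congruence subgroup} if it contains the image of $B^1\cap U^1$ for some open compact subgroup $U^1\subset B^1(\BA_f)$. The groups of \cite{Qiu} are of this kind. Let $X=X_\Gamma$ be the smooth compactification of $\Gamma\bsl\BH$. It has a canonical model over $F^{\rm ab}$. Let $e$ be the Hodge class \cite[3.1.3]{YZZ2} divided by its degree. Every cusp has class $e$, by the Manin--Drinfeld theorem. If $\Gamma$ is torsion-free, then $K=(2g-2)e$.

A \emph{Hecke correspondence} on $X$ is the closure in $X^2$ of the image of $\{(\gamma z,z):z\in\BH\}$, where $\gamma\in B^+$. A \emph{Heegner divisor} is a divisor on $X$ which is supported on CM points and defined over $F^{\rm ab}$. This includes the classical Heegner divisors of all conductors, and their twists by genus characters. Let
$$R^*(X^n)\subset\Ch^*(X^n)$$
be the subalgebra generated by the pullbacks, under the projections to $X$ and $X^2$, of $e$, of the Heegner divisors and of the Hecke correspondences.

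\begin{thm}\label{thm:main}
Let $\Gamma$ be any congruence subgroup and $X=X_\Gamma$. For every $n\geq1$, a class in $R^n(X^n)$ of degree $0$ with trivial Albanese image is $0$. For $n=2$ we have moreover
\begin{equation}\label{eq:main}
(\delta\times\delta)_*\big(\Ch^1(X^2)\cdot\wh e+R^1(X^2)\cdot R^1(X^2)\big)=0.
\end{equation}
\end{thm}

We deduce this from three identities.

\begin{thm}\label{thm:three}
Let $X$ be as above, and let $P,Q\in R^1(X)$ have degree $0$. In $\Ch^2(X^2)$:
\begin{enumerate}
\item $\Delta_*e=e\times e$;
\item $\Delta_*P=P\times e+e\times P$;
\item $P\times Q=0$.
\end{enumerate}
\end{thm}

The Albanese kernel with integral coefficients is torsion-free \cite{Roj}. So we also get integral statements, such as the following.

\begin{cor}
If $D,D'$ are Heegner divisors of degree $0$ with integral coefficients, then $D\times D'$ is rationally equivalent to $0$ on $X^2$. So is $Z_K$, if $\Gamma$ is torsion-free.
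\end{cor}

Identity (1) gives the first summand of \eqref{eq:main}. It removes from \eqref{eq:qiu} the restrictions on the level and on the field of definition. Identities (2) and (3) are the main new results. Unlike (1), they are not formal consequences of the Manin--Drinfeld theorem when $X$ is a modular curve.

We do not prove the whole Beilinson--Bloch conjecture for $X^2$. In particular, we do not treat $(x-e)\times(y-e)$ for individual CM points $x,y$ which are not defined over $F^{\rm ab}$.

\subsection{Rank two motives and incoherence}
The motive $h^1(X)$ is assembled from motives of rank two. Kimura's theory gives a Pl\"ucker relation for each of them, and (1) follows. This part extends the method of \cite{Qiu}, which goes back to \cite{BV}.

For (2), we project Kudla's generating series of special 0-cycles on $X^2$ to the Albanese kernel. The result is a Hilbert--Siegel cusp form of genus 2 and weight 2 whose standard $L$-function has a pole. Such a form is a theta lift from a quaternary quadratic space over $F$. But its local components come from a collection of local spaces that violates the product formula. So the form is zero.

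For (3), the Pl\"ucker relation and (2) settle the case where $P$ and $Q$ are Chow--Heegner points, in the sense of \cite{DRS}, attached to one auxiliary form $h$. It remains to find a single $h$ that serves for two given eigenforms. This is a simultaneous nonvanishing problem for central values of degree 6 $L$-functions, and we solve it using a cusp form on $\Mp_4$.

The proof of (3) quotes results that rest on Arthur's endoscopic classification, among them the preprints \cite{Che,CCZ,Haa}. They are stated in Section \ref{sec:inputs}. The proofs of (1) and (2), and of the vanishing for products of two Hecke correspondences (Corollary \ref{cor:products}), do not use them.

\subsection{Relation to other work}
Relations of type (3) have been found on certain products of curves by Love and Gazaki \cite{Lov,GL}. Prasanna and Srinivas treated some pairs of elliptic curves by means of Heegner points, as reported in \cite{Lov}.

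The modularity of Kudla's series in Chow groups is due to W.~Zhang \cite{Zha} and Yuan--Zhang--Zhang \cite{YZZ1}, assuming convergence. Convergence over $\BQ$ is due to Bruinier and Westerholt-Raum \cite{BR}. For our cuspidal series over $F$, we include a short proof of convergence by the method of Pollack \cite{Pol1,Pol2}. The use of a theta lift to produce a prescribed Fourier coefficient in Section \ref{sec:FJ} is modelled on \cite{KRS}.

\subsection{Structure of the paper}
Sections \ref{sec:motives}, \ref{sec:siegel} and \ref{sec:heegner} prove parts (1), (2) and (3) of Theorem \ref{thm:three}, in this order. Theorem \ref{thm:main} is deduced in Section \ref{sec:end}.

\section{Rank two motives of a Shimura curve}\label{sec:motives}
We decompose the algebra of Hecke correspondences according to twist classes of automorphic representations, and prove a Pl\"ucker relation for each class. From now on, Chow groups and cohomology have coefficients in $\BC$.

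\subsection{Reductions}\label{sec:red}
A \emph{modular map} $X_{\Gamma'}\to X_\Gamma$ is a map induced by $z\mapsto\gamma z$ with $\gamma\in B^+$. It is finite and defined over $F^{\rm ab}$. Pullback and pushforward along modular maps, and along products of two of them, preserve the line spanned by $e$, the span of the Heegner divisors, and the span of the Hecke correspondences. Pullback is injective and preserves the Albanese kernel. So in proving our theorems we may shrink $\Gamma$. We assume henceforth that $\Gamma=B^1\cap U^1$ and that this group is torsion-free. By strong approximation, $\Gamma$ is dense in $U^1$.

Let $U=U^1U'$, where $U'\subset B^\times(\BA_f)$ is an open compact subgroup normalized by $U^1$. Let $Y$ be the compactification of the Shimura curve
$$B^\times\bsl(\BC-\BR)\times B^\times(\BA_f)/U.$$
Its set of components is $F^\times_+\bsl\BA_f^\times/\nrd U$.

If $U'$ is small enough, the identity component of $Y$ is $X$. To see this, fix an open compact subgroup $U''$ normalized by $U^1$ with $U''\cap B^1(\BA_f)\subset U^1$. By Chevalley's theorem on units, for small $U'\subset U''$ every unit in $\nrd U'$ is the square of a unit in $U''$. Then $B^+\cap U\subset F^\times\Gamma$. We always choose $U'$ this small.

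\begin{lem}\label{lem:fixed}
If $z$ is a Hecke correspondence on $X$, then $\Delta^*z\in R^1(X)$.
\end{lem}
\begin{proof}
If $z=\Delta$, then $\Delta^*z=-K$ is a multiple of $e$. Otherwise $z$ meets $\Delta$ properly, in a divisor defined over $F^{\rm ab}$. Its support consists of cusps and of fixed points of nonscalar elements of $B^+$. The latter are CM points.
\end{proof}

\subsection{Twist classes}\label{sec:twist}
On $Y$, let $e$ and $\delta$ be the sums of the corresponding classes of the components, and let $\wh e=e\times[Y]+[Y]\times e$. The algebra $\delta\circ\Ch^1(Y^2)\circ\delta$ is the endomorphism algebra of the Jacobian of $Y$, tensored with $\BC$. So it acts faithfully on $H^1(Y)$. Recall Lieberman's formula $(a\times b)_*z=b\circ z\circ a^t$.

Let $a$ be an irreducible component of a Hecke operator $UgU$. The two pullbacks of the Hodge bundle to $a$ agree, and the Hodge bundle has the same degree on all components of $Y$. Hence $a$ commutes with $\delta$. By the projection formula, if $b$ is another such component, then
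\begin{equation}\label{eq:commute}
(a\times b)_*(z\cdot\wh e)=\big((a\times b)_*z\big)\cdot\wh e\qquad(z\in\Ch^1(Y^2)).
\end{equation}
The classes $a\circ\delta$ span an algebra $\cM(Y)$ with unit $\delta$, stable under transposition. Let $\cM$ be its part supported on $X^2$. It is spanned by the classes $z-d\,\wh e$, where $z$ is a Hecke correspondence on $X$ and $d$ is its degree.

We have the usual decomposition
$$H^1(Y)=\bigoplus_\pi\pi_f^U\otimes\BC^2.$$
Here $\pi$ runs over the infinite-dimensional automorphic representations of $B^\times$ of parallel weight 2, and $\BC^2$ has Hodge types $(1,0)$ and $(0,1)$. We identify $\pi$ with its Jacquet--Langlands transfer. Its central character $\chi_\pi$ is trivial at infinity. The Hecke algebra maps onto $\prod_\pi\End(\pi_f^U)$, so the projector $\delta_\pi$ onto the $\pi$-summand lies in $\cM(Y)$.

A \emph{twist class} $c$ is a class of such $\pi$ modulo twisting by characters. Put $\delta_c=\sum_{\pi\in c}\delta_\pi$. Let $\cM_c$ be the intersection of $\cM$ with the two-sided ideal of $\cM(Y)$ generated by $\delta_c$. By \cite[Theorem 4.1.2]{Ram}, the eigenvalues on $\pi$ of the spherical Hecke algebras of $B^1(F_v)$, for almost all $v$, determine the twist class of $\pi$. This gives the following lemma.

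\begin{lem}\label{lem:eigen}
Let the spherical Hecke algebras of $B^1(F_v)$, for almost all $v$, act on $\cM$ through the first factor of $X^2$. Each simultaneous eigenspace is contained in some $\cM_c$.\qed
\end{lem}

\begin{lem}\label{lem:omega}
Suppose $\delta_c\neq0$. There are a projector $p\in\cM(Y)$ with $\dim pH^1(Y)=2$ and elements $\omega,\omega'\in\cM(Y)$ such that
$$(p\times p)_*\omega=\omega=\omega^t,\qquad\omega\circ\omega'=p,$$
and such that $\delta_c$ lies in the two-sided ideal generated by $\omega$.
\end{lem}
\begin{proof}
Call $p$ elementary if it is a rank one idempotent of $\End(\pi_f^U)$ for some $\pi\in c$. Then $\dim pH^1(Y)=2$, and $\delta_c$ is a sum of elementary projectors.

Any two elementary projectors $p,p'$ are equivalent, meaning that $p=b\circ a$ and $p'=a\circ b$ with $a\in p'\cM(Y)p$ and $b\in p\cM(Y)p'$. Indeed, suppose that they belong to $\pi$ and $\pi\otimes\chi$. At a small enough level, $\chi\circ\nrd$ is a function on the set of components. Multiplication by it is a linear combination of components of the diagonal. By Schur's lemma, it maps $\pi_f\otimes\BC^2$ to $(\pi\otimes\chi)_f\otimes\BC^2$ by a tensor product of two isomorphisms. Composing it with the pullback, a suitable Hecke operator and the pushforward gives $a$. In the same way $\chi^{-1}$ gives $b$.

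Fix an elementary $p$, belonging to $\pi$. Then $p^t$ is elementary and belongs to $\pi^\vee=\pi\otimes\chi_\pi^{-1}$. The construction with $\chi=\chi_\pi^{\pm1}$ gives $\omega\in p\cM(Y)p^t$ and $\omega'$ with $\omega\circ\omega'=p$. Everything is now clear except the symmetry of $\omega$.

Let $\kappa$ be the involution $[z,g]\mapsto[\bar z,g]$ of $Y$. It commutes with Hecke operators. It also fixes the function $\chi_\pi\circ\nrd$, because $\chi_\pi$ is trivial at infinity. So $\omega$ is a linear combination of cycles stable under $\kappa\times\kappa$. As $\kappa$ is antiholomorphic, the $\BC$-linear map $(\kappa\times\kappa)^*$ sends the class of $\omega$ to its negative.

Choose $x\neq0$ of type $(1,0)$ in $pH^1(Y)$, and put $y=\kappa^*x$. The class of $\omega$ has type $(1,1)$, so it equals $\alpha\,x\otimes y+\beta\,y\otimes x$. We have just shown that $\beta=-\alpha$. Transposition acts on $H^1\otimes H^1$ by $u\otimes v\mapsto-v\otimes u$. Thus $\omega^t=\omega$ in cohomology, and hence in $\cM(Y)$.
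\end{proof}

\subsection{Vanishing results}
The motive $(Y,p)$ is finite-dimensional, and its cohomology is odd of dimension 2. So $\Sym^3(Y,p)=0$ \cite{Kim}. Symmetrizing $\omega\times\omega$ in the last three factors gives the Pl\"ucker relation
\begin{equation}\label{eq:plucker}
\omega_{12}\cdot\omega_{34}+\omega_{13}\cdot\omega_{24}+\omega_{14}\cdot\omega_{23}=0\quad\text{in }\Ch^2(Y^4),
\end{equation}
where $\omega_{ij}$ is the pullback of $\omega$ from the factors $i,j$.

\begin{prop}\label{prop:FP}
We have $\Delta_*e=e\times e$ on $X^2$, and $(\delta\times\delta)_*(\Ch^1(X^2)\cdot\wh e)=0$.
\end{prop}
\begin{proof}
For $z\in\cM(Y)$, put $\xi(z)=(\delta\times\delta)_*(z\cdot\wh e)$. By \eqref{eq:commute}, $\xi$ commutes with $(a\times b)_*$ for all $a,b\in\cM(Y)$. Thus $\xi(\omega)$ is symmetric and fixed by $(p\times p)_*$. So $\xi(\omega)=(\omega\times\omega)_*\xi'$, where $\xi'=(\omega'\times\omega')_*\xi(\omega)$ is a symmetric 0-cycle.

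Apply \eqref{eq:plucker} to $\xi'$, as a correspondence from the first two factors to the last two. The first term gives 0 for dimension reasons, and each of the other two gives $\xi(\omega)$. Hence $\xi(\omega)=0$. By Lemma \ref{lem:omega}, $\xi(\delta_c)=0$ for all $c$, so $\xi(\delta)=0$. On $X^2$, this class is $2(\Delta_*e-e\times e)$.

For any $z\in\Ch^1(X^2)$ we now get
$$z\cdot(e\times[X])=([\Delta]\times z)_*\Delta_*e=e\times z_*e,$$
which is killed by $(\delta\times\delta)_*$. The same holds for $z\cdot([X]\times e)$.
\end{proof}

\begin{prop}\label{prop:block}
If $z,w\in\cM_c$, then $\Delta^*z\times\Delta^*w$ lies in the span of the intersection products $\cM\cdot\cM$.
\end{prop}
\begin{proof}
Write $\omega(a,b)=(a\times b)_*\omega$ for $a,b\in\cM(Y)$ supported on $Y\times X$. These classes lie in $\cM$, and their span contains $\cM_c$ by Lemma \ref{lem:omega}. Push \eqref{eq:plucker} forward by $a\times b\times a'\times b'$, and pull back along $(x,y)\mapsto(x,x,y,y)$. We obtain
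\[\Delta^*\omega(a,b)\times\Delta^*\omega(a',b')=-\omega(a,a')\cdot\omega(b,b')-\omega(a,b')\cdot\omega(b,a').\qedhere\]
\end{proof}

\section{Special 0-cycles on the square}\label{sec:siegel}
We show that Kudla's special 0-cycles on $X^2$ have no component in the Albanese kernel.

\subsection{Generating series}
Let $V=(B,\nrd)$, and let $V_0$ be its trace zero subspace, so that $V=F\oplus V_0$. The group
$$H=\mathrm{GSpin}(V)=\{(b_1,b_2)\in B^\times\times B^\times:\nrd b_1=\nrd b_2\}$$
acts by $x\mapsto b_1xb_2^{-1}$. Away from the cusps, $X^2$ and $X$ are connected Shimura varieties for $V$ and $V_0$. We recall their special cycles \cite{Kud,YZZ1}.

A vector $x\in V$ of totally positive norm defines the curve $\{(xz,z)\}$ in $\BH^2$. If $x\in V^m$ spans a totally positive subspace of dimension $k$, let $Z(x)$ be the cycle on $X^2$ defined by the intersection of the corresponding curves, multiplied by the $(m-k)$-th power of the tautological class. The tautological class is a multiple of $\wh e$. For other $x$, put $Z(x)=0$. For a Schwartz function $\varphi\in\cS(V(\BA_f)^m)$ invariant under $\Gamma^2$, and $T\in\Sym_m(F)$, put
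$$Z(T,\varphi)=\sum_{x}\varphi(x)Z(x),$$
where $x$ runs over the $\Gamma^2$-orbits in $V^m$ with Gram matrix $T$. In the same way, $\varphi\in\cS(V_0(\BA_f))^\Gamma$ and $t\in F$ define a divisor $Z_0(t,\varphi)$ on $X$. In it, a vector of totally positive norm contributes its fixed point in $\BH$.

We shall always apply $\delta_*$ or $(\delta\times\delta)_*$ to these cycles. Since these projectors kill all classes supported on the boundary, the cusps cause no ambiguity.

\begin{lem}\label{lem:span}
The $Z_0(t,\varphi)$ with $t$ totally positive span the space of Heegner divisors.
\end{lem}
\begin{proof}
Let $x\in V_0$ have norm $t$, let $z\in\BH$ be its fixed point, and let $E^1$ be the norm one torus of the CM field $E=F(x)$. The $U^1$-orbit of $x$ is open and compact in the adelic quadric $\nrd=t$. It is enough to consider those $\varphi$ which restrict on this quadric to the characteristic function of such an orbit.

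By the Skolem--Noether theorem, a rational point of the orbit is $\gamma x\gamma^{-1}$ with $\gamma\in B^\times\cap U^1\BA_{E,f}^\times$. Then $\nrd\gamma$ is a local norm from $E$ at every place other than $\tau$. So it is a global norm, and we may take $\gamma\in B^1$. By strong approximation, $Z_0(t,\varphi)$ is therefore the sum of the distinct points $[z,k]$ with $k\in E^1(\BA_f)$. The Artin map sends $E^1(\BA_f)$ onto $\mathrm{Gal}(E^{\rm ab}/F^{\rm ab})$. By Shimura's reciprocity law, these points form the Galois orbit of $[z,1]$ over $F^{\rm ab}$.
\end{proof}

Let $\psi$ be the character of $F\bsl\BA$ which is $e^{2\pi ix}$ at the real places, and let $\rho$ denote the Weil representations attached to $\psi$. Let $W_T$ be the standard holomorphic Whittaker function at infinity, of parallel weight half the dimension of the quadratic space. For $g\in\Mp_2(\BA)$, put
\begin{align*}
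P(g,\varphi)&=\sum_t\delta_*Z_0(t,\rho(g_f)\varphi)\,W_t(g_\infty),&&\varphi\in\cS(V_0(\BA_f))^\Gamma,\\
A(g,\varphi)&=\sum_t(\delta\times\delta)_*Z(t,\rho(g_f)\varphi)\,W_t(g_\infty),&&\varphi\in\cS(V(\BA_f))^{\Gamma^2}.
\end{align*}
The constant terms vanish, and $A$ has coefficients in $\cM$. For $\varphi_1\in\cS(\BA_f)$, let $\theta(g,\varphi_1)$ be the holomorphic theta series of weight $1/2$ of the quadratic form $x^2$.

\begin{thm}[{\cite{Bor}, \cite[Theorem 1.3 and Section 3]{YZZ1}}]\label{thm:YZZ}
The series $P$ and $A$ are holomorphic cusp forms of weights $3/2$ and $2$. The statement for $P$ also holds with $V_0$ replaced by $x^\perp$, for $x\in V$ of totally positive norm. If $\varphi_1\otimes\varphi$ is $\Gamma^2$-invariant, then
\begin{equation}\label{eq:pullback}
\delta_*\Delta^*A(g,\varphi_1\otimes\varphi)=\theta(g,\varphi_1)P(g,\varphi).
\end{equation}
\end{thm}

The goal of this section is the next theorem.

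\begin{thm}\label{thm:special}
For all $T\in\Sym_2(F)$ and $\varphi\in\cS(V(\BA_f)^2)^{\Gamma^2}$, we have $(\delta\times\delta)_*Z(T,\varphi)=0$.
\end{thm}

\subsection{A Siegel modular form}
Write $m(\alpha)$, for $\alpha\in\GL_2$, and $n(b)$, for $b\in\Sym_2$, for the usual elements of the Siegel parabolic of $\Sp_4$. Let $N$ be the group of the $n(b)$. Let $J$ be the Jacobi group: the semidirect product of $\SL_2$ and the Heisenberg group $N_J$ with center $\{n(\diag(*,0))\}$. It contains $N$.

Fix $\varphi$, and a linear form $\lambda$ on $\Ch^2(X^2)$ with $\lambda=\lambda\circ(\delta\times\delta)_*$. For $g\in\Sp_4(\BA)$, put
$$a_T(g_f)=\lambda\big(Z(T,\rho(g_f)\varphi)\big),\qquad\phi_T(g)=a_T(g_f)W_T(g_\infty).$$
By Proposition \ref{prop:FP}, $\phi_T=0$ unless $T$ is totally positive definite. The $\phi_T$ are right invariant under a common open subgroup of $\Sp_4(\BA_f)$. The definitions give
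\begin{equation}\label{eq:Psym}
\phi_T(n(b)g)=\psi(\tr Tb)\phi_T(g),\qquad\phi_T(m(\gamma)g)=\phi_{{}^t\gamma T\gamma}(g)\quad(\gamma\in\GL_2(F)).
\end{equation}

\begin{lem}\label{lem:jacobi}
For totally positive $t\in F$, the series $\phi_t=\sum_{T_{11}=t}\phi_T$ converges absolutely and is left $J(F)$-invariant. For fixed $g$, the function $j\mapsto\phi_t(jg)$ is bounded on $J(\BA)$.
\end{lem}
\begin{proof}
This is the argument of \cite{Zha,YZZ1}. We can absorb $g_f$ into $\varphi$. Modulo $J(F_\infty)$ and the maximal compact subgroup, $g_\infty=m(\diag(a,1))$, and this element multiplies all the terms by one constant. So we may take $g=1$.

Sum over $x=(x_1,x_2)$ by first fixing $x_1$, of norm $t$. The action of $J(\BA_f)$ does not move the variable $x_1$, so only finitely many $\Gamma^2$-orbits of $x_1$ occur. Each gives a Shimura curve $\iota:C\to X^2$ attached to $x_1^\perp$. The form $\lambda\circ\iota_*$ kills the Hodge class of $C$, so it factors through $\delta_*$.

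Write $\varphi(x_1,\cdot)=\sum_i\varphi_i'\otimes\varphi_i''$ according to $V=Fx_1\oplus x_1^\perp$. The Jacobi group acts on $\varphi'_i$ by the Schr\"odinger--Weil representation of index $t$, and on $\varphi''_i$ through $\Mp_2$. So the contribution of $x_1$ is
$$\sum_i\vartheta(j,\varphi_i')\,\lambda\big(\iota_*P(j,\varphi_i'')\big),$$
where $\vartheta$ is the Jacobi theta function of index $t$, and $P$ is evaluated at the image of $j$ in $\Mp_2(\BA)$. The first factor is automorphic of moderate growth. The second is a cusp form by Theorem \ref{thm:YZZ}.
\end{proof}

\begin{lem}\label{lem:converge}
The series $\phi=\sum_T\phi_T$ converges absolutely. It is a holomorphic cusp form on $\Sp_4(\BA)$ of parallel weight $2$.
\end{lem}
\begin{proof}
We follow the strategy of \cite{Pol1}. Let $d=[F:\BQ]$ and $\Nm=\Nm_{F/\BQ}$. Implied constants depend only on $F$ and the level of $\varphi$.

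Write $g\in\Sp_4(\BA_f)$ as $n\,m(\alpha)k$ with $k\in\Sp_4(\wh O_F)$, and let $\Lambda=F^2\cap\alpha\wh O_F^2$. If $a_T(g)\neq0$, the quadratic form $T$ has bounded denominators on $\Lambda$. Let $D(T,g)$ be the discriminant of the $\BZ$-lattice $(\Lambda,\tr_{F/\BQ}T)$, and put
$$b(T,g)=|a_T(g)|/\Nm(\det T),\qquad\beta(D)=\sup\{b(T,g):D(T,g)\leq D\}.$$
By \eqref{eq:Psym}, both $D(T,g)$ and $b(T,g)$ are invariant under the action of $\GL_2(F)$ on pairs $(T,g)$. There are finitely many classes of definite integral lattices of bounded discriminant, so $\beta(D)$ is finite. We claim that
\begin{equation}\label{eq:beta}
\beta(D)\leq D\,\beta(D^{3/4})\quad\text{for large }D.
\end{equation}

Take $(T_0,g_0)$ with $a_{T_0}(g_0)\neq0$ and $D(T_0,g_0)\leq D$. By Minkowski's theorem, $\Lambda$ has a nonzero vector $x$ with $\Nm T_0(x)\ll D^{1/2}$. Change the basis so that its first vector lies in $Fx$. Using the finiteness of the class number and the unit theorem, we may assume that $g_0$ lies in a fixed compact set, and that $t=(T_0)_{11}$ satisfies $t_v\ll D^{1/(2d)}$ at every real place $v$. Put $g_\infty=m(\diag(t^{-1/2},1))$ and
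$$L=\sup_{j\in J(\BA)}|\phi_t(jg_0g_\infty)|,$$
which is finite by Lemma \ref{lem:jacobi}.

At each real place, the imaginary parts of the points $j_\infty g_\infty(i)$ are exactly the matrices
$$\begin{pmatrix}t^{-1}+yu^2&yu\\yu&y\end{pmatrix},\qquad y>0,\ u\in\BR.$$
For $T$ with first row $(t,r)$, put $s_v=y_v\det T_v/t_v$. Then
\begin{equation}\label{eq:size}
|\phi_T(jg_0g_\infty)|=b(T,j_fg_0)\prod_{v\mid\infty}s_v\exp\Big(-2\pi\big(1+s_v+\tfrac{y_v}{t_v}(r_v+t_vu_v)^2\big)\Big).
\end{equation}
The left side is at most $L$, since $\phi_T$ is a Fourier coefficient of $\phi_t$ along $N\subset J$. Choosing $s_v=1$ and $u_v=-r_v/t_v$ gives
\begin{equation}\label{eq:bL}
b(T,j_fg_0)\leq e^{4\pi d}L\qquad(T_{11}=t,\ j_f\in J(\BA_f)).
\end{equation}

By reduction theory for $\SL_2$, in the definition of $L$ we may restrict $j_f$ to a fixed compact set, and assume that the $y_v$ are bounded below. Then $(r,\det T)$ lies in a fixed lattice in $F_\infty^2$, and $D(T,j_fg_0)\asymp\Nm\det T$. For some $c_1>0$, the product in \eqref{eq:size} is at most
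$$\exp\Big(-c_1D^{-1/(2d)}\sum_v\big(\det T_v+(r_v+t_vu_v)^2\big)\Big).$$
The sum of these quantities over all $T$ is $\ll D^{3/4}$. If $D(T,j_fg_0)>D^{3/4}$, then $\det T_v\gg D^{3/(4d)}$ for some $v$. So the sum over such $T$ is $\ll D^{3/4}\exp(-c_2D^{1/(4d)})$, with $c_2>0$. Using \eqref{eq:bL} for these terms, we get
$$L\ll D^{3/4}\beta(D^{3/4})+L\,D^{3/4}\exp(-c_2D^{1/(4d)}).$$
For large $D$, the last term can be absorbed in the left side. Now \eqref{eq:bL} for $T_0$ proves \eqref{eq:beta}.

Iterating \eqref{eq:beta} gives $\beta(D)\leq CD^4$ for a constant $C$ and all $D\geq1$, so $\phi$ converges absolutely. It is invariant under the rational Siegel parabolic and under $J(F)$, and these generate $\Sp_4(F)$. It is cuspidal because only definite $T$ occur.
\end{proof}

\subsection{Incoherence}
We use two results about an irreducible cuspidal representation $\Pi$ of $\Sp_4(\BA)$.
\begin{itemize}
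\item[(KR)] If a partial standard $L$-function $L^S(s,\Pi)$ has a pole at $s=1$, then $\Pi$ has a nonzero theta lift to $\mathrm O(V')$, for some 4-dimensional quadratic space $V'$ over $F$ of square discriminant \cite[Theorem 7.2.5]{KR2}; see also \cite{KRS}.
\item[(SZ)] At any place $v$, the dimensions of first occurrence of $\Pi_v$ in two different Witt towers of the same discriminant have sum at least 12 \cite{SZ}. So $\Pi_v$ occurs in the Weil representation of at most one 4-dimensional space of square discriminant.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Suppose that $\phi\neq0$ for some $\lambda$ and $\varphi$. Let $\Pi$ be an irreducible summand of the cuspidal representation generated by $\phi$.

We first compute its $L$-function. Choose $U$ as in Section \ref{sec:red}, with $U'$ so small that $(U\times U)\cap H(\BA_f)$ fixes $\varphi$. The Shimura surface for $H$ of this level maps to $Y^2$, and its only component over $X^2$ is $X^2$ itself. Extend $\lambda$ by zero on the other components of $Y^2$. Then $a_T(g)$ is the value of $\lambda$ on the image in $Y^2$ of Kudla's adelic special cycle. That cycle depends on the Schwartz function equivariantly for the Hecke operators of $H$ \cite[Section 5]{Kud}.

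The decomposition $\lambda=\sum\lambda\circ(\delta_\pi\times\delta_{\pi'})_*$ writes the system $(a_T)_T$ as a finite sum of systems indexed by pairs $(\pi,\pi')$. The diagonal $\BA_f^\times\subset H(\BA_f)$ acts trivially on $V$, so only pairs with $\chi_\pi\chi_{\pi'}=1$ contribute.

Let $v$ be outside a large finite set $S$. By \cite{Ral}, each spherical Hecke operator of $\Sp_4(F_v)$ acts on $\varphi_v$ as the spherical Hecke operator of $\SO(V_v)$ obtained from it through $\SO_4(\BC)\subset\SO_5(\BC)$. So the system indexed by $(\pi,\pi')$ is a Hecke eigenfunction of $g$, with Satake parameter $1\oplus(\pi_v\otimes\pi'_v)$. Hence, for one such pair,
$$L^S(s,\Pi)=\zeta_F^S(s)L^S(s,\pi\times\pi').$$
The second factor does not vanish at $s=1$ \cite{Sha}. So (KR) gives a space $V'$. After replacing $V'$ by $-V'$ if necessary, every $\Pi_v$ is a quotient of the Weil representation of $V'_v$.

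On the other hand, $\varphi\mapsto\phi$ is $\Sp_4(\BA_f)$-equivariant, and its domain is a direct summand of $\cS(V(\BA_f)^2)$. So for finite $v$, $\Pi_v$ is a quotient of the Weil representation of $V_v$. For real $v$, $\Pi_v$ is the irreducible lowest weight module of scalar weight 2. This is the summand generated by the Gaussian in the Weil representation of the space of signature $(4,0)$.

By (SZ), $V'_v\cong V_v$ for all $v\neq\tau$, while $V'_\tau$ has signature $(4,0)$ and $V_\tau$ has signature $(2,2)$. So the Hasse invariants of $V$ and $V'$ differ at exactly one place. This contradicts the product formula.
\end{proof}

\subsection{Intersections of Hecke correspondences}
\begin{proof}[Proof of Theorem \ref{thm:three} (2)]
By Lemma \ref{lem:span} and Proposition \ref{prop:FP}, it is enough to show that $(\delta\times\delta)_*\Delta_*Z_0(t,\varphi_0)=0$ for totally positive $t$. Let $T=\diag(1,t)$. On the closed subset of $V(\BA_f)^2$ with Gram matrix $T$, the function
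$$(x_1,x_2)\mapsto 1_{U^1}(x_1)\,\varphi_0(x_2x_1^{-1})$$
is locally constant, compactly supported and invariant under $U^1\times U^1$. Extend it to an invariant Schwartz function $\varphi$. Each rational orbit contributing to $Z(T,\varphi)$ has a representative $(1,x_2)$, where $x_2\in V_0$ is unique up to $\Gamma$. Hence $Z(T,\varphi)=\Delta_*Z_0(t,\varphi_0)$, and Theorem \ref{thm:special} applies.
\end{proof}

\begin{cor}\label{cor:products}
For Hecke correspondences $z,w$ on $X$, we have $(\delta\times\delta)_*(z\cdot w)=0$.
\end{cor}
\begin{proof}
The curve $z$ is the image of a map $\iota=(f_1,f_2):C\to X^2$, where the $f_i$ are modular maps. So $z\cdot w$ is a multiple of $(f_1\times f_2)_*\Delta_*\iota^*w$. By Lemma \ref{lem:fixed}, $\iota^*w\in R^1(C)$. Now apply Theorem \ref{thm:three} (1) and (2) to $C$.
\end{proof}

Together with Propositions \ref{prop:FP} and \ref{prop:block}, this gives the following.

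\begin{cor}\label{cor:block}
If $z,w\in\cM_c$, then $\delta_*\Delta^*z\times\delta_*\Delta^*w=0$.\qed
\end{cor}

\section{Products of Heegner divisors}\label{sec:heegner}
To deduce Theorem \ref{thm:three} (3) from Corollary \ref{cor:block}, we prove a nonvanishing result for forms of weight $3/2$.

\subsection{Forms of weight $3/2$}
Put $\ep_v=-1$ if $v$ is real or $B_v$ is a division algebra, and $\ep_v=1$ otherwise. Thus $\prod_v\ep_v=-1$.

Put $\psi'=\ol\psi$. We define parameters of metaplectic groups by the $\psi'$-theta correspondence with odd-dimensional spaces of trivial discriminant, as in \cite{GI}. The split such space of dimension $2k+1$ is the sum $E_k$ of the form $x^2$ and $k$ hyperbolic planes. Note that the Weil representation of $(V_0,\psi)$ is that of $(-V_0,\psi')$, and that $-V_0$ has trivial discriminant.

Say that an irreducible cuspidal representation $\sigma$ of $\Mp_2(\BA)$ is \emph{of type $B$} if
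\begin{itemize}
\item it is generated by holomorphic forms of parallel weight $3/2$;
\item it does not consist of unary theta series;
\item for finite $v$, $\sigma_v$ is a quotient of $\cS(V_{0,v})$.
\end{itemize}
By Waldspurger \cite{Wal}, the parameter of such a $\sigma$ is a cuspidal representation $\pi$ of $\PGL_2(\BA)$ of parallel weight 2. Moreover, $\sigma_v$ is the member of the local packet with sign $\ep_v$, and
$$\ep(\tfrac12,\pi)=\prod_v\ep_v.$$
In particular, $\pi_v$ is square-integrable when $\ep_v=-1$, and $\pi$ determines $\sigma$.

\begin{prop}\label{prop:common}
Let $\sigma_1,\sigma_2$ be of type $B$. There are holomorphic forms $\phi_i\in\sigma_i$ of weight $3/2$, theta series $\theta_i=\theta(\cdot,\varphi_i)$ with $\varphi_i\in\cS(\BA_f)$, and a near equivalence class of cusp forms on $\SL_2(\BA)$ in which $\phi_1\theta_1$ and $\phi_2\theta_2$ both have nonzero components.
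\end{prop}

This is obvious if $\sigma_1=\sigma_2$. So we assume that the parameters $\pi_1,\pi_2$ are distinct.

\subsection{Results on periods}\label{sec:inputs}
We quote four results. Let $\nu$ be the Schr\"odinger--Weil representation of the Jacobi group, of index 1 with respect to $\psi'$. For a group $G$, write $[G]=G(F)\bsl G(\BA)$.

\smallskip\noindent
(a) \emph{Multiplicity formula} \cite[Theorem 1.4]{GI}, with \cite{Ish}. The members of the packet of $\Mp_4(F_v)$ with parameter $\pi_{1,v}\oplus\pi_{2,v}$ are labelled by pairs of signs $(\eta_{1,v},\eta_{2,v})$. The constraints are that $\eta_{i,v}=1$ unless $\pi_{i,v}$ is square-integrable, and that $\eta_{1,v}=\eta_{2,v}$ if $\pi_{1,v}\cong\pi_{2,v}$. A restricted tensor product of members occurs in the discrete spectrum if and only if $\prod_v\eta_{i,v}=\ep(\frac12,\pi_i)$ for $i=1,2$.

\smallskip\noindent
(b) \emph{Local Fourier--Jacobi models.} Let $\wt\pi_v$ be the member with label $(\eta_{1,v},\eta_{2,v})$. Let $h_v$ be an irreducible unitary generic representation of $\GL_2(F_v)$, restricted to $\SL_2(F_v)$. If $\Hom_{J(F_v)}(\wt\pi_v\otimes h_v\otimes\ol\nu_v,\BC)\neq0$, then
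$$\eta_{i,v}=\ep(\tfrac12,\pi_{i,v}\times h_v\times h_v^\vee)\qquad(i=1,2).$$
This is a case of \cite[Conjecture 17.3]{GGP}. It is proved in \cite{Ato} for finite $v$, and in \cite{CCZ,Che} for real $v$. The regularity hypothesis in \cite{Ato} holds, since $L(s,\Ad h_v)$ has no pole at $s=1$.

\smallskip\noindent
(c) \emph{Global Fourier--Jacobi periods} \cite[Theorem 4]{Haa}. Let $\wt\pi$ be a cuspidal representation as in (a), and let $h$ be a unitary cuspidal representation of $\GL_2(\BA)$. If the integral over $[J]$ is nonzero on $\wt\pi\otimes h\otimes\ol\nu$, then
$$L(\tfrac12,\pi_1\times\Ad h)\,L(\tfrac12,\pi_2\times\Ad h)\neq0.$$

\smallskip\noindent
(d) \emph{Trilinear periods} \cite[Theorem 7.1]{GaGu}, \cite[Section 4]{YQiu}. Let $\sigma$ be cuspidal on $\Mp_2(\BA)$, with cuspidal parameter $\pi$ and local signs $\ep_v$, and let $h$ be as in (c). Suppose that $L(\frac12,\pi\times\Ad h)\neq0$, and that $\ep_v=\ep(\frac12,\pi_v\times h_v\times h_v^\vee)$ for all $v$. Then $\int_{[\SL_2]}\phi\,\theta\,\xi\neq0$ for some $\phi\in\sigma$, some $\xi\in h$, and some theta function $\theta$ of $(x^2,\psi)$.

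\subsection{Simultaneous nonvanishing}\label{sec:FJ}
By (a), the labels $(\ep_v,\ep_v)$ define a discrete automorphic representation $\wt\pi$ of $\Mp_4(\BA)$. It is tempered, because the $\pi_i$ are \cite{Bla}. So it is cuspidal.

\begin{lem}\label{lem:lift}
The $\psi'$-theta lift of $\wt\pi$ to $\mathrm O(E_3)$ is nonzero.
\end{lem}
\begin{proof}
By the tower property, we may assume that the lifts to the smaller $E_k$ vanish. We then use the Rallis inner product formula \cite[Theorem 1.3]{GQT}. Its $L$-value is $L(\frac32,\pi_1)L(\frac32,\pi_2)\neq0$. Its local factors are the normalized doubling zeta integrals at $s=1$. Each of them is a nonzero invariant pairing between $\wt\pi_v^\vee\otimes\wt\pi_v$ and a degenerate principal series $I_v$ of $\Mp_8(F_v)$. We must show that it is nonzero on the submodule $R_v\subset I_v$ of Siegel--Weil sections from $E_{3,v}$.

For finite $v$, this is equivalent to the nonvanishing of the local theta lift \cite[Section 11]{GQT}. Since $\eta_{1,v}\eta_{2,v}=1$, the representation $\wt\pi_v$ already lifts to $E_{2,v}$, and hence to $E_{3,v}$.

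Let $v$ be real. Up to a common sign, the $K$-types of $I_v$ have highest weights $\frac12+2\mu$, with $\mu\in\BZ^4$ dominant, each occurring once. As $E_{3,v}$ has signature $(4,3)$, the $K$-types of $R_v$ are those for which $\mu$ has at most three negative entries \cite{KR1,Zhu}. So all coordinates of all weights of $I_v/R_v$ have the same sign.

If the pairing vanished on $R_v$, then $\wt\pi_v$ would therefore be a lowest or a highest weight module. Its infinitesimal character is $(\frac12,\frac12)$. A lowest weight module with lowest $K$-type $(k_1,k_2)$, where $k_1\geq k_2$, has infinitesimal character $(k_1-1,k_2-2)$. So $\wt\pi_v$ or its dual would have $k_1=k_2=\frac32$. That module is not tempered, a contradiction.
\end{proof}

\begin{lem}\label{lem:index}
Some form in $\wt\pi$ has a nonzero Fourier coefficient along $N$ for a character $\psi'(\tr Tb)$ with $T_{11}=1$.
\end{lem}
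\begin{proof}
By $\GL_2(F)$-equivariance, it suffices to find a nonzero coefficient for a form $T$ that represents 1.

Let $\Phi\neq0$ be the theta lift of some $\phi\in\wt\pi$ to $\mathrm O(E_3)$. The unipotent radical of the stabilizer of an isotropic line is isomorphic to $E_2$. Every character of $[E_2]$ is trivial on some isotropic line of $E_2$, because $E_2$ has Witt index 2. Such a line gives the one-parameter subgroup $\wedge^2I$ attached to an isotropic plane $I\subset E_3$. So $\Phi$ has a nonzero constant term along some $\wedge^2I$.

Use the mixed model $\cS(W(\BA)^2)\otimes\cS(E_1(\BA)^2)$ attached to $I$, where $W=F^4$ is the symplectic space. The group $\Sp_4$ acts on the first factor by linear substitutions, and $a\in\wedge^2I$ acts through $\psi'(a\langle w_1,w_2\rangle)$. We get a function $f\in\cS(W(\BA)^2)$ and a genus 2 theta function $\Theta$ of $E_1$ such that
$$\int_{[\Sp_4]}\Psi(g)\sum_{\langle w_1,w_2\rangle=0}f(g^{-1}w_1,g^{-1}w_2)\,dg\neq0,\qquad\Psi=\ol\phi\,\Theta.$$
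The integral converges absolutely, since $\phi$ is cuspidal. The stabilizer $G$ of a pair $(w_1,w_2)$ in the sum is conjugate to $N$, $J$ or $\Sp_4$. By unfolding, a translate of $\Psi$ has a nonzero integral over $[G]$, for one of these three groups.

In each case, the constant term of $\Psi$ along $N$ is not identically zero. Indeed, otherwise its constant term along the maximal unipotent subgroup vanishes as well. Its translates then integrate to zero over $[J]$ and $[\Sp_4]$, because the constant functions on $[\SL_2]$ and $[\Sp_4]$ are $L^2$-limits of pseudo-Eisenstein series from the Borel subgroup.

So $\phi$ has a nonzero $T$-th coefficient, where $T$ is the Gram matrix of two vectors of $E_1$. If $T$ is nondegenerate, then for some $a\in F^\times$,
$$T\oplus\langle a\rangle\cong E_1\cong\langle1,-a,a\rangle.$$
By Witt cancellation, $T$ represents 1.

If $T$ is degenerate, we may assume $T_{11}=0$. Then the constant term of $\phi$ along the center of $N_J$ is nonzero. Expand it along the abelian quotient of $N_J$. The trivial character does not occur, by cuspidality, and $\SL_2(F)$ permutes the other characters transitively. So $\phi$ has a nonzero coefficient for some $T'$ with $T'_{11}=0$ and $T'_{12}=1$. This form is hyperbolic, so it represents 1.
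\end{proof}

\begin{prop}\label{prop:h}
There is a unitary cuspidal representation $h$ of $\GL_2(\BA)$ such that, for $i=1,2$ and all $v$,
$$L(\tfrac12,\pi_i\times\Ad h)\neq0,\qquad\ep(\tfrac12,\pi_{i,v}\times h_v\times h_v^\vee)=\ep_v.$$
\end{prop}
\begin{proof}
By Lemma \ref{lem:index} and the theta decomposition, there are $\phi\in\wt\pi$ and a theta function $\vartheta\in\nu$ for which
$$g\mapsto\int_{[N_J]}\phi(ng)\ol{\vartheta(ng)}\,dn$$
is a nonzero function on $[\SL_2]$. It is rapidly decreasing.

If it were not cuspidal, it would pair nontrivially with a unitary Eisenstein series in general position. At a real place $v$, this would give a functional as in (b), with $h_v$ a unitary principal series. For such $h_v$ the epsilon factor in (b) is 1, whereas $\eta_{i,v}=-1$. So the function is cuspidal.

Every cuspidal representation of $\SL_2(\BA)$ occurs in the restriction of one of $\GL_2(\BA)$. Hence the function pairs nontrivially with some $h$. Now apply (b) and (c).
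\end{proof}

\subsection{Reduction to weight two}
The representation $h$ need not have weight 2. We correct this by rearranging a fourfold product.

\begin{proof}[Proof of Proposition \ref{prop:common}]
Let $\cV_i\subset L^2([\SL_2])$ be the closed span of the products $\phi\theta$, where $\phi\in\sigma_i$ and $\theta$ is any theta function of $(x^2,\psi)$. By Proposition \ref{prop:h} and (d), $\cV_i$ is not orthogonal to some irreducible constituent $\tau_i$ of the restriction of $\ol h$ to $[\SL_2]$. By multiplicity one for $\SL_2$ \cite{Ram}, $\tau_i\subset\cV_i$.

Denote conjugation by $\diag(D,1)$, for $D\in F^\times$, by a superscript $D$. Each $\tau_i$ has a conjugate which is $\psi$-generic, and the $\psi$-generic constituent is unique. So $\tau_1=\tau_2^D$ for some $D$. All archimedean weights in $\cV_1$ and $\cV_2$ are positive, so $D$ is totally positive. In particular, $\sigma_2^D$ again has lowest weight $3/2$. Since $\cV_1$ and $\cV_2^D$ are not orthogonal, the form
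$$\Lambda(\phi_1,\phi_2,\varphi)=\int_{[\SL_2]}\phi_1(g)\ol{\phi_2(g)}\,\theta_q(g,\varphi)\,dg\qquad(\phi_1\in\sigma_1,\ \phi_2\in\sigma_2^D,\ \varphi\in\cS(\BA^2))$$
is nonzero. Here $\theta_q$ is the theta function of $q=x^2-Dy^2$.

Let $\mathcal N$ be the space of archimedean vectors on which $\Lambda$ vanishes for all choices of the finite components. It is closed and stable under the diagonal action of $\SL_2(F_\infty)$. It is stable under $\SO(q)(F)$, because $\theta_q$ is invariant under this group. By weak approximation, it is stable under $\SO(q)(F_\infty)$.

Let $u_0\in\sigma_{1,\infty}\otimes\ol{\sigma^D_{2,\infty}}$ be the product of the lowest weight vector and the highest weight vector, and let $\varphi_0$ be the Gaussian. We claim that $u_0\otimes\varphi_0\notin\mathcal N$. Suppose the contrary.

In the Fock model $\mathcal F=\bigotimes_{v\mid\infty}\BC[z_v,w_v]$ we have $\varphi_0=1$. The Lie algebra of $\SO(q)(F_v)$ acts by a combination of $z_vw_v$ and $\partial_{z_v}\partial_{w_v}$ with nonzero coefficients. So $u_0\otimes\varphi\in\mathcal N$ for all polynomials $\varphi$ in the $z_vw_v$, that is, for all $\varphi$ of weight 0. Vectors of nonzero total weight lie in $\mathcal N$ by invariance. Hence $u_0\otimes\mathcal F\subset\mathcal N$.

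The vectors $u$ with $u\otimes\mathcal F\subset\mathcal N$ form a submodule for the diagonal action of the Lie algebra of $\SL_2(F_\infty)$. A lowest weight vector tensored with a highest weight vector generates the whole tensor product of the two modules. Thus $\Lambda=0$. This contradiction proves the claim.

By the claim, there are holomorphic $\phi_i\in\sigma_i$ and $\theta_i$, of weights $3/2$ and $1/2$, such that $\phi_1\theta_1$ is not orthogonal to an archimedean translate of $(\phi_2\theta_2)^D$. Conjugation by $\diag(D,1)$ preserves each near equivalence class, and distinct classes are orthogonal. The proposition follows.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{thm:three} (3)]
Suppose that it fails. By Lemma \ref{lem:span}, there is a linear form $\lambda$ on $\Ch^2(X^2)$ such that the functions
\begin{equation}\label{eq:two}
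(g,g')\mapsto\lambda\big(P(g,\varphi)\times P(g',\varphi')\big),\qquad\varphi,\varphi'\in\cS(V_0(\BA_f))^\Gamma,
\end{equation}
are not all zero. Their span is a module over $\Mp_2(\BA_f)\times\Mp_2(\BA_f)$. The space of cusp forms of weight $3/2$ is semisimple and multiplicity free \cite{Wal}. So there are irreducible cuspidal $\sigma_1,\sigma_2$ such that the span contains $\phi_1\otimes\phi_2$ for all holomorphic $\phi_i\in\sigma_i$ of weight $3/2$.

Both $\sigma_i$ are of type $B$. Indeed, their finite parts are quotients of $\cS(V_0(\BA_f))^\Gamma$, which is a direct summand of $\cS(V_0(\BA_f))$. Suppose that $\sigma_i$ consisted of unary theta series. At almost all $v$, it would correspond to a character of $\SO(V_{0,v})$. The spherical Hecke algebra of $B^1(F_v)$ would then act on the $\sigma_i$-component of $P(\cdot,\varphi)$ as it does on the trivial representation. But its eigenvalues on the Jacobian of $X$ are those on $H^1(X)$, which come from infinite-dimensional unitary representations.

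Choose $\phi_i$, $\theta_i=\theta(\cdot,\varphi_i)$ and a near equivalence class as in Proposition \ref{prop:common}. Let $\mathrm{pr}$ be the projection to this class. Write $\phi_1\otimes\phi_2$ as a finite sum of functions \eqref{eq:two}. After shrinking $\Gamma$ and composing $\lambda$ with the normalized pushforward, we may assume that all the functions $\varphi_1\otimes\varphi$ and $\varphi_2\otimes\varphi'$ which occur are $\Gamma^2$-invariant. By \eqref{eq:pullback}, the nonzero function $\mathrm{pr}(\phi_1\theta_1)\otimes\mathrm{pr}(\phi_2\theta_2)$ is a sum of terms
$$\lambda\big(\delta_*\Delta^*(\mathrm{pr}A)(g,\varphi_1\otimes\varphi)\times\delta_*\Delta^*(\mathrm{pr}A)(g',\varphi_2\otimes\varphi')\big).$$

At almost all $v$, each spherical Hecke operator of $\SL_2(F_v)$ acts on the characteristic function of $\mathrm M_2(O_{F_v})$, through the Weil representation, as the same operator of $B^1(F_v)$ does through left multiplication. This is Eichler's commutation relation; see \cite{Ral}. So all the values of $\mathrm{pr}A$ above lie in one eigenspace of Lemma \ref{lem:eigen}, and hence in one $\cM_c$. By Corollary \ref{cor:block}, every term vanishes. This is a contradiction.
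\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A product of $n$ generators of $R^*(X^n)$ defines a graph on $\{1,\dots,n\}$. It has an edge for each Hecke correspondence, and a loop for each class pulled back from $X$. The product is the exterior product of the classes attached to the connected components. For dimension reasons, it vanishes unless every component has as many edges as vertices.

Consider such a component, with $m$ vertices. The Hecke correspondences along a spanning tree meet properly, since their intersection is finite over each factor. Their product is a combination of images of maps $(f_1,\dots,f_m):C\to X^m$, where the $f_i$ are modular maps. By Lemma \ref{lem:fixed}, the remaining edge pulls back to a class $ae+P\in R^1(C)$ with $\deg P=0$. By repeated use of Theorem \ref{thm:three} (1) and (2), the small diagonal of $C^m$ pushes this class forward to
$$a\,e\times\dots\times e+\sum_{i=1}^m e\times\dots\times P\times\dots\times e,$$
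with $P$ in the $i$-th place. Applying $f_1\times\dots\times f_m$, we see that $R^n(X^n)$ is spanned by exterior products of elements of $R^1(X)$.

By Theorem \ref{thm:three} (3), an exterior product with two factors of degree 0 vanishes. So every element of $R^n(X^n)$ has the form
$$a\,e\times\dots\times e+\sum_{i=1}^n e\times\dots\times P_i\times\dots\times e,\qquad\deg P_i=0.$$
Its degree is $a$. If $a=0$, its Albanese image is $(P_1,\dots,P_n)$. This proves the first assertion. For $n=2$, such a class is killed by $(\delta\times\delta)_*$. Together with Proposition \ref{prop:FP}, this gives \eqref{eq:main}.
\end{proof}

\end{document}
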